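# Fundamental groups of singular fibers of holomorphic Lagrangian fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every fiber of a Lagrangian fibration on a holomorphic symplectic Kähler manifold has the fundamental group of a compact flat Riemannian manifold. There is no restriction on the singularities of the fiber, on its codimension in the family, or on the singularities of the base. In particular, a fiber with finite fundamental group is simply connected. Over a smooth base without multiple fibers in codimension one, the local vanishing cycles always span a primitive sublattice.

## 1. Introduction

All spaces are complex analytic. Let $M$ be a connected Kähler manifold of dimension $2d$, possibly non-compact, with a holomorphic symplectic form $\sigma$. By a Lagrangian fibration we mean a proper surjective morphism $f:M\to B$ onto a normal space, with connected fibers, whose general fiber is Lagrangian. A general fiber $X$ is then a complex torus, and all fibers have pure dimension $d$ ([Ma], [CKS]).

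For $d=1$, Kodaira's list shows that the fundamental group of a fiber is $\mathbf Z^2$, $\mathbf Z$ or trivial. For arbitrary $d$, Hwang and Oguiso described the fibers over general points of the discriminant [HO1] and their multiplicities [HO2]; see also [Ki1]. Over deeper points no such list is known. These fibers include the compactified Jacobians of integral plane curves and the nilpotent cones of Hitchin systems.

This paper gives a structure theorem valid for all of them. Fix any $b\in B$ and put $F=f^{-1}(b)_{\rm red}$. A nearby general fiber specializes to $F$. Let $\Lambda\subset\pi_1(F)$ be the image of $\pi_1(X)$. A *Bieberbach group* is a finitely generated, torsion-free, virtually abelian group. Equivalently, it is the fundamental group of a compact flat Riemannian manifold [AK].

**Theorem 1.1 (Main Theorem)** *For every Lagrangian fibration $f:M\to B$ and every $b\in B$, the group $\pi_1(F)$ is a Bieberbach group. More precisely:*

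*(i) $\pi_1(F)$ is torsion-free, and $\Lambda$ is a normal free abelian subgroup with finite quotient $G$.*

*(ii) There are integers $a,r\ge0$ with $a+r\le d$ such that a finite covering of $F$ is homeomorphic to $(S^1)^{2a}\times Y$ with $\pi_1(Y)\cong\mathbf Z^r$.*

*(iii) Suppose that $B$ is smooth. Then $|G|$ divides the multiplicity of every component of $f^{-1}(b)$. If $f$ has no multiple fibers in codimension one near $b$, then $\pi_1(F)=\Lambda$.*

*Moreover, the fundamental group of every compact flat Kähler manifold occurs as $\pi_1(F)$, and every finite group occurs as $G$.*

The essential assertion is the absence of torsion. It fails for general torus fibrations on Kähler manifolds. It also fails for Lagrangian fibrations once $M$ is allowed isolated quotient singularities (Example 6.3).

The proof yields a second result, on the Hodge theory of an arbitrary fiber. For a compact analytic subset $Y$ of a Kähler orbifold, let
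$$\mathsf h^k(Y)=H^k(Y,\mathbf C)/{\rm Fil}^1H^k(Y,\mathbf C),$$
where ${\rm Fil}$ is the Hodge filtration. For smooth $Y$ this is $H^k(Y,\mathcal O_Y)$.

**Theorem 1.2** *Let $F'\to F$ be the covering corresponding to $\Lambda$. Then cup product gives an isomorphism $\bigwedge^k\mathsf h^1(F')\cong\mathsf h^k(F')$ for every $k$. Hence $\mathsf h^k(F)\cong(\bigwedge^k\mathsf h^1(F'))^G$.*

Here are two consequences. A class in $H_1(X,\mathbf Z)$ is a *vanishing cycle at $b$* if it becomes zero on specializing, along some path near $b$, to the fiber over a general point of a divisor in the discriminant.

**Corollary 1.3** *(i) If $\pi_1(F)$ is finite, then $F$ is simply connected, $\mathsf h^k(F)=0$ for $k>0$, and the smooth locus of the germ $(B,b)$ is simply connected.*

*(ii) Suppose that $B$ is smooth and $f$ has no multiple fibers in codimension one. Then, for every $b$, the vanishing cycles at $b$ span a primitive sublattice $L\subset H_1(X,\mathbf Z)$, and $\pi_1(F)=H_1(X,\mathbf Z)/L$.*

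The lattice $L$ depends only on $f$ in codimension one. So (ii) is a necessary condition, at points of any codimension, for a Lagrangian fibration given in codimension one to have a smooth symplectic completion.

At a general point of the discriminant, Theorem 1.1 can be read off from [HO1], [HO2] and [Ki1]. At deeper points, the closest results we know are those of Huybrechts–Xu [HX] and Müller–Xu [MX], which exclude isolated quotient singularities of the base. The torus action used below is part of the group action constructed by de Cataldo, Kim and Schnell [CKS]. Their freeness theorem, which follows ideas of Ngô, is a cohomological counterpart of Theorem 1.1 (ii). We construct directly what we need. The new ingredients are Theorem 1.2 and a fixed point theorem deduced from it by Kähler reduction.

For compact hyperkähler manifolds fibered over projective space, multiple fibers in codimension one are excluded in [Ki2], [KOS] and [KV]. A classification of compact hyperkähler manifolds with $b_2\ge5$ has also been announced (see [EM]). Our statements are local and use none of this.

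We stop short of a classification of the fibers themselves. In particular, we do not determine the ratio between the multiplicity of $f^{-1}(b)$ and $|G|$, which can exceed 1 by Hellmann's example [He]. Nor do we decide exactly which non-Kähler Bieberbach groups occur; some do (Example 6.2).

## 2. Review of general singular fibers with some complements

We replace $B$ by its intersection with a small ball around $b$. Then $F$ is a deformation retract of $M$, and further shrinking changes none of the fundamental groups considered. We fix a Kähler form $\omega$.

The cohomology of a compact analytic subset $Y$ of a Kähler orbifold has a functorial mixed Hodge structure, defined by a semi-simplicial resolution $Y_\bullet$ ([De], [Fu]). We use three standard facts.

- The projection $H^k(Y,\mathbf C)\to\mathsf h^k(Y)$ factors naturally through $H^k(Y,\mathcal O_Y)$.
- $H^1(Y)$ has only the types $(0,0),(0,1),(1,0)$.
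- $W_0H^1(Y)$ vanishes on any compact Kähler manifold mapping holomorphically to $Y$.

The reduction in Section 4 leads out of the class of Lagrangian fibrations, so we work in a larger class. A *torus fibration* $g:N\to B$ is a proper, surjective, equidimensional morphism with connected fibers, with the following two properties.

- $N$ is a Kähler orbifold with a nowhere vanishing holomorphic volume form.
- Outside a proper analytic subset $\Delta\supset{\rm Sing}\,B$, the morphism $g$ is a smooth family of complex tori.

We again write $F$ for the reduced fiber over $b$, $X$ for a general fiber, and $\omega$ for the Kähler form, and we shrink $B$ as above. Put $n=\dim X$. The monodromy group $\Gamma$ is the image of $\pi_1(B\setminus\Delta)$ in the automorphisms of $H^1(X,\mathbf R)$. It preserves
$$\psi(u,v)=\int_Xu\wedge v\wedge\omega^{n-1}.$$
The class of $\omega$ is a symplectic form on $H_1(X,\mathbf R)$. It identifies this space with $H^1(X,\mathbf R)$, and corresponds to a non-zero multiple of $\psi$.

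Choose a disk through $b$ meeting $\Delta$ at most at $b$. It gives $H^1(X)$ a limit mixed Hodge structure. The form $\psi$ is a morphism to $\mathbf R(-1)$ and polarizes ${\rm gr}^W_1$. The restriction
$${\rm sp}:H^k(F)=H^k(N)\longrightarrow H^k(X)=\textstyle\bigwedge^kH^1(X)$$
is a morphism of mixed Hodge structures. Indeed, it factors through the cohomology of the central fiber of a normal crossing model over the disk ([PS, Chapter 11]). It follows that

$(*)$ *if $E\subset W_1H^1(X)$ is a mixed Hodge substructure, then the radical of $\psi|_E$ is $W_0E$.*

**Proposition 2.1** *For a torus fibration, ${\rm sp}$ induces an injection on $\mathsf h^k(F)$ for every $k$. It also induces an isomorphism $H^1(F,\mathbf R)\cong H^1(X,\mathbf R)^\Gamma$.*

*Proof.* The space $N$ has rational singularities and trivial canonical sheaf. So $R^kg_*\mathcal O_N$ is torsion-free, by the theorem of Kollár and Takegoshi ([Ko], [Ta]) applied to a resolution.

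Suppose ${\rm sp}(u)=0$. The section of $R^kg_*\mathcal O_N$ defined by $u$ vanishes off $\Delta$, hence everywhere. Therefore $u$ vanishes in $H^k(F,\mathcal O_F)$, and so in $\mathsf h^k(F)$. This proves the first assertion. For $k=1$, it shows that the kernel of ${\rm sp}$ has no part of type $(0,0)$ or $(0,1)$, so the kernel is zero.

Surjectivity in degree one is a case of the local invariant cycle theorem, for which we give a direct argument. By the Blanchard–Deligne degeneration theorem, an invariant class extends to a class $u\in H^1(g^{-1}(B\setminus\Delta),\mathbf R)$. After subtracting a class from $B\setminus\Delta$, we may assume that the fiber integral of $u\wedge\omega^n$ is zero.

Every divisor in $g^{-1}(\Delta)$ dominates a divisor of $B$. Restrict to a general disk transversal to the latter, with central fiber $\sum m_jE_j$. Let $r_j$ be the residue of $u$ along $E_j$. The divisor $\sum r_jE_j$ is cohomologically trivial, so Zariski's lemma gives $r_j=cm_j$ for a constant $c$. Integrating $u\wedge\omega^n$ over the preimage of a circle gives
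$$0=\sum_j r_j\int_{E_j}\omega^n=c\int_X\omega^n .$$
Thus all residues vanish. Since $N$ is a rational homology manifold, $u$ extends to $N$. $\Box$

We call a symplectic transformation $\tau$ *elementary* in two cases: if it is a transvection (possibly the identity), or if ${\rm Im}(\tau-1)$ is a non-degenerate plane. In both cases ${\rm Ker}(\tau-1)={\rm Im}(\tau-1)^\perp$.

The following known consequence of the theory of Hwang and Oguiso is all we need from it.

**Proposition 2.2** *The monodromy $\tau$ of a Lagrangian fibration around any prime divisor $D\subset B$ is elementary.*

*Proof.* We may assume that $D$ lies in the discriminant and that $b$ is a general point of $D$. By [HO2, Proposition 2.1], the group $\mathbf C^{d-1}$ acts near $F$, preserving the fibers, with discrete stabilizers. Moreover, ${\rm Sing}\,F$ is a finite union of compact orbits. Let $A$ be one of these orbits, or let $A=F$ if $F$ is smooth.

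A non-zero vector field $\xi$ of this action has no zero on $A$. So the $\bar\partial$-closed form $\iota_\xi\omega$ has non-zero class in $H^1(A,\mathcal O_A)$ ([LS, Theorem 1]). This class comes from $H^1(F,\mathcal O_F)$. Hence $\mathsf h^1(F)\to\mathsf h^1(A)$ has rank at least $d-1$, and $\dim{\rm gr}^W_1H^1(F)\ge 2d-2$.

By Proposition 2.1 and $(*)$, the transformation $\tau$ is the identity on a non-degenerate subspace of codimension two. On the orthogonal plane it has determinant 1. So on that plane it is either unipotent or has no eigenvalue 1. $\Box$

We say that a Lagrangian fibration is *of abelian type* at $b$ if $\Lambda=\pi_1(F)$.

**Proposition 2.3** *(1) $\Lambda$ is normal in $\pi_1(F)$, and the quotient $G$ is finite.*

*(2) Let $M'\to M$ be the covering given by a subgroup of finite index in $\Lambda$, and let $M'\to B'\to B$ be the Stein factorization. Then $M'\to B'$ is a Lagrangian fibration of abelian type at the unique point over $b$.*

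*(3) If $f$ is of abelian type, then $B_{\rm reg}$ is simply connected and $\Gamma$ is generated by elementary transformations.*

*Proof.* The group $\pi_1(f^{-1}(B\setminus\Delta))$ surjects onto $\pi_1(M)$. By the homotopy sequence of a fiber bundle, $\Lambda$ is normal and $G$ is a quotient of $\pi_1(B\setminus\Delta)$.

Take a $d$-dimensional submanifold $S$, contained in a coordinate ball of $M$, which meets $F$ in an isolated point. After shrinking, $S$ is connected, and it is finite and surjective over $B$. The image of $\pi_1(S\setminus f^{-1}(\Delta))$ has finite index in $\pi_1(B\setminus\Delta)$, and it is trivial in $G$. This proves (1).

In (2), the preimage of $F$ is a deformation retract of $M'$, so it is connected. A general fiber of $M'\to B'$ is the covering of $X$ defined by the preimage of $\pi_1(M')$ in $\pi_1(X)$. Its fundamental group therefore surjects onto $\pi_1(M')$.

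For (3), the set $f^{-1}({\rm Sing}\,B)$ has codimension at least two in the manifold $M$. Hence $\pi_1(M)=\pi_1(f^{-1}(B_{\rm reg}))$. This group surjects onto $\pi_1(B_{\rm reg})$, and $\Lambda$ maps trivially. So $B_{\rm reg}$ is simply connected, and $\pi_1(B\setminus\Delta)$ is generated by loops around divisors. Now apply Proposition 2.2. $\Box$

## 3. Fixed points in the pure case

**Proposition 3.1** *Let $g:N\to B$ be a torus fibration whose monodromy group is generated by elementary transformations. Then $\bigwedge^k\mathsf h^1(F)\to\mathsf h^k(F)$ is an isomorphism for every $k$.*

*Proof.* Write $H=H^1(X,\mathbf C)=H'\oplus H''$, where
$$H'=\bigoplus_qI^{1,q},\qquad H''=\bigoplus_qI^{0,q}$$
in Deligne's bigrading of the limit mixed Hodge structure. The form $\psi$ vanishes on $H''\times H''$. The bigrading is compatible with morphisms and tensor products. So Proposition 2.1 gives identifications
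$$\mathsf h^k(F)={\rm Im}({\rm sp})\cap\textstyle\bigwedge^kH'',\qquad \mathsf h^1(F)=H^\Gamma\cap H''.$$
It therefore suffices to show that every $\Gamma$-invariant $u\in\bigwedge^kH''$ lies in $\bigwedge^k(H^\Gamma)$.

For $x\in H$, let $\iota_x$ be contraction with $\psi(x,\cdot)$. A transvection along $x$ acts on $\bigwedge^kH$ as $1+c\,x\wedge\iota_x$, for a constant $c$. Let $\tau\in\Gamma$ be elementary and let $x\in{\rm Im}(\tau-1)$. We claim that
$$x\wedge\iota_xu=0.$$
This is clear if $\tau$ is a transvection. Otherwise $H=P\oplus P^\perp$ with $P={\rm Im}(\tau-1)$. Here $\tau$ is trivial on $P^\perp$ and fixes no non-zero vector of $P$. So $u$ has no component in $P\otimes\bigwedge^{k-1}P^\perp$. Hence $u$ is invariant under all of ${\rm SL}(P)$, which contains the transvections along $x$. This proves the claim.

Now write $x=x'+x''$. Then $\iota_xu=\iota_{x'}u$ lies in $\bigwedge^{k-1}H''$. The component of $x\wedge\iota_xu$ in $H'\otimes\bigwedge^{k-1}H''$ is $x'\otimes\iota_{x'}u$. It vanishes, so $\iota_xu=0$, whether or not $x'=0$.

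Thus $u$ lies in the $k$-th exterior power of
$$\bigcap_\tau{\rm Im}(\tau-1)^\perp=\bigcap_\tau{\rm Ker}(\tau-1)=H^\Gamma .\qquad\Box$$

This argument is an analogue of the classical fact that the exterior invariants of a reflection group come from its fixed vectors.

The next statement is a standard form of the holomorphic Lefschetz formula.

**Proposition 3.2** *Let $\gamma$ be a fixed point free automorphism of prime order of a compact analytic subset $Y$ of a Kähler orbifold. Then*
$$\mathcal L(Y):=\sum_k(-1)^k{\rm tr}(\gamma\,|\,\mathsf h^k(Y))=0 .$$

*Proof.* Take an equivariant resolution $\tilde Y\to Y$ which is an isomorphism outside $Z={\rm Sing}\,Y$. Let $\tilde Z$ be the preimage of $Z$. The Mayer–Vietoris sequence gives
$$\mathcal L(Y)=\mathcal L(\tilde Y)+\mathcal L(Z)-\mathcal L(\tilde Z).$$
The action is free on all three spaces. The first term vanishes by the Atiyah–Bott formula, and the other two vanish by induction on the dimension. $\Box$

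In the situation of Proposition 3.1 we have $\mathcal L(F)=\det(1-\gamma\,|\,\mathsf h^1(F))$. This detects nothing when $\gamma$ has invariants in $H^1(F)$. We first remove the invariants when they are pure of weight one.

**Proposition 3.3** *In the setting of Proposition 3.1, let $\gamma$ be an automorphism of $F$ with $\gamma^p=1$, where $p$ is prime. Let a compact real torus $K$ act on $F$ by biholomorphisms. Let $\theta:F\to K$ be a continuous $K$-equivariant map with $\theta\circ\gamma=\theta$. Assume that*
$$\theta^*H^1(K,\mathbf R)=H^1(F,\mathbf R)^\gamma$$
*and that $\psi$ is non-degenerate on this space. Then $\gamma$ has a fixed point.*

*Proof.* By $(*)$, the mixed Hodge substructure $E=H^1(F)^\gamma$ is pure of weight one. Through $\theta^*$, it makes $K$ a complex torus.

A class in ${\rm Fil}^1E$ is a holomorphic one-form on the initial term of a semi-simplicial resolution of $F$, whose two pull-backs to the next term agree. Over a contractible open subset of $F$, this cocycle is a coboundary. So it has local primitives on $F$ which are continuous, and holomorphic on the resolution.

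Integrating these forms gives a continuous map $\alpha:F\to K$. It is homotopic to $\theta$ and holomorphic on the resolution, so its fibers are analytic. An automorphism of $F$ acting trivially on $E$ changes $\alpha$ by a translation.

For elements of $K$, these translations define an endomorphism of $K$ homotopic to the identity. So it is the identity, and $\alpha$ is $K$-equivariant.

To treat $\gamma$, write $\alpha=\theta+\varphi$ with $\varphi:F\to{\rm Lie}\,K$ continuous. Then $\varphi\circ\gamma-\varphi$ is constant, because $F$ is connected. The constant is zero, because $\gamma^p=1$. Hence $\alpha\circ\gamma=\alpha$.

Thus $Y=\alpha^{-1}(0)$ is $\gamma$-stable, and the action gives a homeomorphism $K\times Y\to F$. By the Künneth formula, $H^*(Y)$ is the quotient of $H^*(F)$ by the ideal generated by $E$. Proposition 3.1 then gives
$$\mathsf h^*(Y)=\textstyle\bigwedge^*Q,\qquad Q=\mathsf h^1(F)/\mathsf h^1(F)^\gamma .$$
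So $\mathcal L(Y)=\det(1-\gamma\,|\,Q)\ne0$, and Proposition 3.2 gives a fixed point. $\Box$

## 4. Kähler reduction

Invariant classes of weight zero give no holomorphic map to a torus. We remove them by Kähler reduction.

Throughout this section, $f:M\to B$ is a Lagrangian fibration of abelian type. Put
$$\mathfrak t=H_1(X,\mathbf R)^\Gamma,\qquad\mathfrak t_{\mathbf Z}=H_1(X,\mathbf Z)^\Gamma .$$
By Proposition 2.1, the class of $\omega$ identifies $\mathfrak t$ with $H^1(M,\mathbf R)$.

**Proposition 4.1** *The action of $\mathfrak t/\mathfrak t_{\mathbf Z}$ on the smooth fibers by translations extends to an action on $M$ by symplectic biholomorphisms.*

*Proof.* Let $e\in\mathfrak t$. By Proposition 2.1 and the hard Lefschetz theorem, there is a closed one-form $u$ on $M$ such that $(u\wedge\omega^{d-1})|_X$ is Poincaré dual to $e$. Consider the current
$$\beta=f_*(\sigma\wedge u\wedge\omega^{d-1})$$
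on $B_{\rm reg}$. It is closed and of type $(1,0)$, so it is a closed holomorphic one-form.

On $B\setminus\Delta$ we have $\beta(v)=\pm\int_e\iota_v\sigma$, and the forms $\iota_v\sigma$ are all the holomorphic one-forms on the fiber. So, up to sign, the vector field $\xi_e$ dual to $f^*\beta$ under $\sigma$ generates the translations in the direction $e$.

The field $\xi_e$ extends across $f^{-1}({\rm Sing}\,B)$ by Hartogs' theorem. It preserves $\sigma$, and it is complete because it is tangent to the compact fibers. The group relations hold on the smooth fibers, hence everywhere. $\Box$

We write $V_e=\xi_e+\bar\xi_e$ for the corresponding real vector field, and $J$ for the complex structure.

Now let $\gamma$ be an automorphism of $M$ which permutes the fibers and preserves $F$, $\sigma$ and $\omega$. Assume that $\gamma$ has a lift $\tilde\gamma$ to the universal covering with $\tilde\gamma^p=1$, where $p$ is prime. We allow $\gamma=1$.

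The automorphism $\gamma$ acts on $\mathfrak t$, the space of global sections of the homology local system, and it preserves $\mathfrak t_{\mathbf Z}$. The torus $K=\mathfrak t^\gamma/\mathfrak t^\gamma_{\mathbf Z}$ commutes with $\gamma$. After averaging, we may assume that $\omega$ is also $K$-invariant.

The forms $\eta_e=\iota_{V_e}\omega$, for $e\in\mathfrak t^\gamma$, are then closed, and invariant under $K$ and $\gamma$. They represent $E=H^1(M,\mathbf R)^\gamma$. Integrating them gives a map to a compact torus,
$$\theta:M\to R:=E^*/{\rm Im}\,H_1(M,\mathbf Z).$$
On the universal covering, $\tilde\gamma$ changes a primitive of $\eta_e$ by a constant. This constant is zero because $\tilde\gamma^p=1$. Therefore
$$\theta\circ\gamma=\theta .$$

The functions $\omega(V_e,V_{e'})$ are constant, by Cartan's formula. So $\theta$ is equivariant for a homomorphism $\rho:K\to R$. Let $T$ be the identity component of ${\rm Ker}\,\rho$. Its Lie algebra $\mathfrak w$ is the radical of $\omega$ on $\mathfrak t^\gamma$. By $(*)$,

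$(**)$ *$\mathfrak w$ corresponds to $W_0E\subset W_0H^1(F)$.*

Put $R_0=\rho(K)$. The induced map $\mu:M\to R/R_0$ is locally a moment map for $T$, with values in $\mathfrak w^*$. Choose a regular value $c$ and set
$$N=\mu^{-1}(c)/T .$$
Both $\gamma$ and $K/T$ act on $N$. After a translation, $\theta$ induces a $\gamma$-invariant map $\theta_1:N\to R_0$. It is equivariant for the isogeny $K/T\to R_0$.

**Proposition 4.2** *The induced map $g:N\to B$ is a torus fibration. If $X_1$ denotes its general fiber, the following hold.*

*(1) $H_1(X_1,\mathbf R)=\mathfrak w^\perp/\mathfrak w$ with the symplectic form induced by $\omega$, and $\pi_1(X_1)\to\pi_1(R_0)$ is surjective.*

*(2) The monodromy group of $g$ is generated by elementary transformations.*

*(3) $H^1(N,\mathbf R)^\gamma=\theta_1^*H^1(R_0,\mathbf R)$, and $\psi$ is non-degenerate on this space.*

*Proof.* The torus $T$ acts on $\mu^{-1}(c)$ with finite stabilizers. So $N$ is a Kähler orbifold [GS]. Its charts are complex slices transversal to the complexified orbits of $T$.

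Contracting $\sigma^d$ with the fields $\xi_e$, for $e$ in a basis of $\mathfrak w$, gives a nowhere vanishing holomorphic volume form on $N$. Since $f$ is constant on the complexified orbits, $g$ is holomorphic and its fibers have pure dimension $d-\dim T$. Clearly $g$ is proper.

Since $f$ is of abelian type, $\pi_1(X)\to\pi_1(R)$ is surjective. Let $\hat X$ be the covering of $X$ defined by the preimage of $\pi_1(R_0)$. This preimage is a lattice in $\mathfrak w^\perp$.

The map $\mu$ lifts to $\hat\mu:\hat X\to\mathfrak w^*$, and $X\cap\mu^{-1}(c)$ is identified with a level set of $\hat\mu$. On each orbit of $J\mathfrak w$, the map $\hat\mu$ is the gradient of a function with Hessian $\omega(V_e,JV_{e'})$. This Hessian is uniformly positive, because $X$ is compact. Hence each such orbit meets the level set exactly once.

So $X_1$ is the quotient of the complex Lie group $\hat X$ by the closed subgroup $\exp(\mathfrak w+J\mathfrak w)$. It is a compact complex torus, and (1) follows. As $T$ acts freely on the smooth fibers, $g$ is smooth over $B\setminus\Delta$. All fibers of $g$ are connected, because $g$ is equidimensional and $B$ is normal.

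Let $\tau$ be an elementary generator of $\Gamma$, acting on $H_1(X,\mathbf R)$ (Proposition 2.3). The space ${\rm Im}(\tau-1)$ is orthogonal to $\mathfrak t$, so it lies in $\mathfrak w^\perp$. If it is a non-degenerate plane, it meets $\mathfrak w$ trivially. Hence $\tau$ induces an elementary transformation of $\mathfrak w^\perp/\mathfrak w$. This proves (2).

Suppose that $x\in\mathfrak w^\perp$ and $(\tau-1)x\in\mathfrak w$. We claim that $(\tau-1)x=0$. For a plane this follows from the previous paragraph. For a transvection along $\delta$, the vector $(\tau-1)x$ is a multiple of $\omega(x,\delta)\delta$. If it were non-zero, we would have $\delta\in\mathfrak w$, and then $\omega(x,\delta)=0$, a contradiction.

Thus Proposition 2.1 gives $\gamma$-equivariant isomorphisms
$$H^1(N,\mathbf R)\cong(\mathfrak w^\perp/\mathfrak w)^\Gamma=(\mathfrak t\cap\mathfrak w^\perp)/\mathfrak w .$$
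The $\gamma$-invariant part is $\mathfrak t^\gamma/\mathfrak w$. It is non-degenerate and has the same dimension as $R_0$. The map $\theta_1^*$ is injective and its image is $\gamma$-invariant, so (3) follows. $\Box$

## 5. Fixed points in the general case

**Proposition 5.1** *For $f$ and $\gamma$ as in Section 4, $\gamma$ has a fixed point on $F$.*

*Proof.* Pull back the isogeny $K/T\to R_0$ by $\theta_1$. This gives a finite covering
$$N'=N\times_{R_0}(K/T)\to N .$$
By Proposition 4.2 (1), $N'\to B$ is a torus fibration whose general fiber is isogenous to $X_1$. So its real monodromy representation is that of $g$. By Proposition 2.1, $H^1(N',\mathbf R)=H^1(N,\mathbf R)$.

Let $\gamma$ act on $N'$ through the first factor, and let $K/T$ act diagonally. The second projection is then $K/T$-equivariant and $\gamma$-invariant. By Proposition 4.2 (2) and (3), we can apply Proposition 3.3 to the central fiber of $N'$.

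So $\gamma$ has a fixed point on that fiber, and hence on $g^{-1}(b)$. This means that, for some $t\in T$, the compact analytic set
$$Z=\{y\in F\mid\gamma y=ty\}$$
is non-empty.

It remains to find a $T$-fixed point in $Z$. Choose $e\in\mathfrak w$ generating a dense subgroup of $T$. The complex flow of $\xi_e$ commutes with $\gamma$ and $t$, so it preserves $Z$. It lifts to a functorial resolution $\tilde Z$.

By $(**)$, the pull-back of $\eta_e$ to $\tilde Z$ equals $dh$ for a real function $h$. Let $y\in Z$ be the image of a point where $h$ is maximal. Then
$$0=dh(JV_e)=\omega(V_e,JV_e)(y).$$
So $V_e(y)=0$. Hence $T$ fixes $y$, and $\gamma y=ty=y$. $\Box$

*Proof of Theorem 1.1 (i)–(iii).* By Proposition 2.3, $\Lambda$ is a normal, finitely generated abelian subgroup of finite index. Choose $k>0$ such that $k\Lambda$ is torsion-free. This subgroup is normal in $\pi_1(M)$. Let $M'\to M$ be the corresponding Galois covering. By Proposition 2.3 (2), $M'$ carries a Lagrangian fibration of abelian type.

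Suppose that $\tilde\gamma\in\pi_1(M)$ has prime order. It does not lie in $k\Lambda$, so it induces a fixed point free automorphism $\gamma$ of $M'$. This automorphism permutes the fibers. It preserves the central fiber and the pull-backs of $\sigma$ and $\omega$. This contradicts Proposition 5.1, and (i) follows.

For (ii), we may assume that $f$ is of abelian type. Apply Section 4 with $\gamma=1$, and put $r=\dim T$ and $2a=\dim R_0$. By $(**)$, these are the dimensions of $W_0H^1(F)$ and ${\rm gr}^W_1H^1(F)$. Proposition 2.1 gives $a+r=\dim\mathsf h^1(F)\le d$.

Choose a $2a$-dimensional subtorus $K'\subset K$ and a quotient $R\to R'$ with connected kernel, such that $K'\to R'$ is an isogeny. The covering $F\times_{R'}K'$ of $F$ is connected. It is homeomorphic to $K'\times Y$, where $Y$ is a fiber of $F\to R'$. Its fundamental group is $\mathbf Z^{2a+r}$ by (i), so $\pi_1(Y)\cong\mathbf Z^r$.

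For (iii), let $S$ be a small ball transversal to a component of $F$ at a general point. The multiplicity of that component is the local degree of $S\to B$. The ball lifts to the covering of $M$ given by $\Lambda$. The base $B'$ of that covering has degree $|G|$ over $B$, so $|G|$ divides the multiplicity.

Finally, when $B$ is smooth, $G$ is generated by loops around the divisors $D\subset\Delta$. A small disk in $M$ transversal to a component of $f^*D$ shows that the order of such a loop divides the multiplicity of that component. If $f^*D$ is not a multiple divisor, the loop is therefore trivial in $G$. $\Box$

*Proof of Theorem 1.2.* Combine Proposition 2.3 (2) and (3) with Proposition 3.1. $\Box$

*Proof of Corollary 1.3.* In (i), $\pi_1(F)$ is trivial by Theorem 1.1. The other assertions follow from Theorem 1.2 and Proposition 2.3 (3).

In (ii), Theorem 1.1 shows that $H_1(X,\mathbf Z)/L$ surjects onto the free abelian group $\pi_1(F)$. It suffices to show that every homomorphism $\chi:H_1(X,\mathbf Z)/L\to\mathbf Q/\mathbf Z$ factors through $\pi_1(F)$.

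Remove from the ball $B$ an analytic set of codimension at least two containing the non-general points of $\Delta$. Call the result $B^\circ$. It has no cohomology in degrees 1 and 2.

The lattice $L$ contains ${\rm Im}(\tau-1)$ for every monodromy $\tau$ around a divisor. So $\chi$ is $\Gamma$-invariant. For $b'\in B^\circ\cap\Delta$, the map $H_1(X,\mathbf Z)\to H_1(f^{-1}(b'),\mathbf Z)$ is surjective by Theorem 1.1 (iii), and its kernel lies in $L$. Hence $\chi$ defines a section of $R^1f_*(\mathbf Q/\mathbf Z)$ over $B^\circ$.

By the Leray spectral sequence, this section comes from $H^1(f^{-1}(B^\circ),\mathbf Q/\mathbf Z)$. That group equals $H^1(M,\mathbf Q/\mathbf Z)$, because $M$ is smooth and $f$ is equidimensional. $\Box$

## 6. Explicit examples

The first example proves the last statement of Theorem 1.1.

**Example 6.1 (Flat Kähler groups)** A compact flat Kähler manifold has the form $A/G$. Here $A=U/U_{\mathbf Z}$ is a complex torus, and the finite group $G$ acts freely on $A$ and faithfully on $U$. The projection
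$$T^*(A/G)=(A\times U^*)/G\longrightarrow U^*/G$$
is a Lagrangian fibration with general fiber $A$. Its reduced fiber over the origin is $A/G$, and $\pi_1(F)/\Lambda=G$.

Every finite group $G$ occurs in this way. Indeed, $G$ acts freely on some real torus $U_0/L_0$ with faithful linear part [AK]. Let it act linearly on a second copy of this torus. The product has the $G$-invariant complex structure of $U_0\otimes\mathbf C$, and $G$ acts freely on it.

The group $G$ need not be the holonomy group of $\pi_1(F)$. For the fiber of multiplicity 5 in [HO2, Example 6.1], $G=\mathbf Z/5$ while $\pi_1(F)=\mathbf Z^2$.

**Example 6.2 (The Klein bottle group)** Let $S$ be the Tate curve $\mathbf C^*/u^{2\mathbf Z}$ over a disk with coordinate $u$. Its central fiber has type $I_2$. If $v$ is the coordinate on $\mathbf C^*$, then $du\wedge dv/v$ is a symplectic form on $S$. Consider the symplectic involutions
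$$\iota(u,v)=(-u,v^{-1}),\qquad\tau(u,v)=(u,uv).$$
The first acts by $-1$ on the fundamental group $\mathbf Z$ of the central fiber. The second has no fixed point and rotates the central fiber.

The quotient $(S\times S)/\langle(\iota,\tau)\rangle$ is therefore smooth, and $(u_1^2,u_2)$ is a Lagrangian fibration on it. The fiber over the origin has the fundamental group of the Klein bottle, which is not a Kähler group.

**Example 6.3 (Necessity of the hypotheses)** Let $A=E_1\times E_2$ be a product of elliptic curves, with non-zero 2-torsion points $p_i\in E_i$. On $T^*A=A\times\mathbf C^2$, consider the symplectic involutions
$$\lambda_1(x,y,s,t)=(-x+p_1,\,y+p_2,\,-s,\,t),$$
$$\lambda_2(x,y,s,t)=(x+p_1,\,-y+p_2,\,s,\,-t).$$
Both act freely, and $\lambda_1\lambda_2=-1$. The quotient by the group they generate is a symplectic orbifold with eight isolated singular points. The map $(s^2,t^2)$ is a Lagrangian fibration of it over $\mathbf C^2$, with general fiber $A$.

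The reduced fiber over the origin is the quotient of the simply connected surface $A/\pm1$ by a fixed point free involution. So its fundamental group is $\mathbf Z/2$. Blowing up the eight singular points gives a Kähler manifold fibered in abelian surfaces, no longer symplectic, whose central fiber still has fundamental group $\mathbf Z/2$.
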